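# Character sheaves with arbitrary coefficients: Drinfeld centers and cells

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected complex reductive group. We prove that perverse character sheaves on $G$ form the Drinfeld center of the abelian Hecke category, over any noetherian coefficient ring of finite global dimension and for arbitrary monodromy. Over an algebraically closed field of any characteristic, we attach a finite tensor category to each two-sided cell. The simple character sheaves are classified by the simple objects in the centers of these categories.

## 1. Introduction

### 1.1. Previous results

Bezrukavnikov, Finkelberg and Ostrik proved two theorems on character $D$-modules with monodromy parameter of finite order.

1. Their abelian category is the Drinfeld center of the abelian category of Harish-Chandra bimodules [BFO, Theorem 3.6].
2. The semisimple objects attached to a two-sided cell form the center of Lusztig's truncated convolution category [BFO, Theorem 5.3]. This classifies the simple character sheaves.

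The strongest extension of (1) known to me is due to Bezrukavnikov, Ionov, Tolmachov and Varshavsky [BITV]. It covers $\ell$-adic sheaves, and sheaves on complex groups with coefficients in a field **whose characteristic does not divide the order of the Weyl group**. Their proof needs this hypothesis to split the unit off the Springer sheaf.

Lusztig extended (2) to $\overline{\mathbb Q}_\ell$-sheaves [L2, L3]; see also [LY]. These proofs use the decomposition theorem, and so need coefficients of **characteristic zero**. In positive characteristic there is a theory on Lie algebras [AHJR, S], but I know of no classification on the group.

Versions of (1) for stable $\infty$-categories are due to Ben-Zvi and Nadler [BZN] and, with modular and integral coefficients, to Eteve [E]. The exactness property behind (1) was extended to other sheaf theories in [CYD, GIT].

### 1.2. New results

Let $G$ be connected reductive over $\mathbb C$, with Borel subgroup $B=TU$ and Weyl group $W$. Put $d=\dim G$, $r=\dim T$ and $\nu=\dim U$. Let $k$ be a commutative noetherian ring of finite global dimension.

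Write $D(X)$ for the bounded derived category of algebraically weakly constructible sheaves of $k$-modules on $X$. Thus stalks need not be finitely generated. Write $D_G(G)$ for the conjugation equivariant version. Convolution is $M*M'=m_*(M\boxtimes M')$, where $m$ is multiplication.

Let $D_{\rm nil}(G)$ consist of the complexes with nilpotent singular support. The category $\mathrm{CS}$ of *character sheaves* consists of the conjugation equivariant perverse sheaves in $D_{\rm nil}(G)$. Its product is ${}^pH^0(F*F')$.

Let $\mathcal H\subset D(G)$ consist of the complexes whose cohomology sheaves are locally constant on each cell $j_w:BwB\hookrightarrow G$. Put $R=k[\pi_1(T)]$, and let $\mathcal L_w$ be the local system on $BwB$ given by the regular representation $R$. Set
$$\Delta_w=j_{w!}\mathcal L_w[r+\ell(w)],\qquad \nabla_w=j_{w*}\mathcal L_w[r+\ell(w)],\qquad \varepsilon=\Delta_1=\nabla_1 .$$

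Give $\mathcal H$ the t-structure for which the autoequivalence $M\mapsto M*\Delta_{w_0}[\nu]$ is t-exact to the perverse t-structure. Its heart $\mathcal A$ is the *abelian Hecke category*. It is monoidal under $M\otimes M'=H^0(M*M')$. For $k=\mathbb C$, its objects of finite rank with fixed generalized monodromy are the Harish-Chandra bimodules of [BFO, §3.2].

**Theorem A.** *The functor $\mathrm{HC}(F)=F*k_U$ induces a braided monoidal equivalence of abelian categories*
$$\mathrm{CS}\ \simeq\ \mathcal Z(\mathcal A).$$
*It identifies the objects with finitely generated stalks on the two sides.*

This includes $k=\mathbb Z$ and the fields of characteristic dividing $|W|$. The monodromy is unrestricted and need not be locally finite.

Now let $k$ be an algebraically closed field. Let $\mathcal T\subset\mathcal A$ be the category of tilting objects (§2.3). For a simple object $L\in\mathcal A$ of finite rank, let $\langle L\rangle$ be the category of subquotients of the objects $X\otimes L\otimes Y$, with $X,Y\in\mathcal T$. A *two-sided cell* $c$ is an equivalence class for the relation $\langle L\rangle=\langle L'\rangle$. Put $\mathcal A_c=\langle L\rangle$ for $L\in c$.

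Let $\mathrm{CS}_c$ be the Serre quotient of $\{F\in \mathrm{CS}:\mathrm{HC}(F)\in\mathcal A_c\}$ by those $F$ for which $\mathrm{HC}(F)$ has no composition factor in $c$.

**Theorem B.** *Let $k$ be algebraically closed, of any characteristic. For each cell $c$ there is a finite tensor category $\mathcal C_c$ and a braided monoidal equivalence*
$$\mathrm{CS}_c\ \simeq\ \mathcal Z(\mathcal C_c).$$
*The category $\mathcal C_c$ is a subquotient of $\mathcal A$, and its simple objects form a subset of $c$. These equivalences give a bijection*
$$\{\text{simple character sheaves of finite rank}\}\ \longleftrightarrow\ \bigsqcup_c \operatorname{Irr}\mathcal Z(\mathcal C_c).$$

Here "finite tensor category" has its meaning in [EGNO]: finite abelian and rigid, with simple unit. The categories $\mathcal C_c$ are constructed in §5.3. We do not compute them type by type. They need not be semisimple (§6), so the literal analogue of [BFO, Theorem 5.3] with semisimple $\mathcal C_c$ is false.

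## 2. The Hecke category

### 2.1. Sheaf theory

We use the following standard facts on weakly constructible complexes; see [MS, §§2–3] and [KS].

- The six operations preserve weak constructibility and constructibility, and $f_*$ satisfies the Künneth formula. Hence $*$ is associative, with unit the skyscraper sheaf $\delta$.
- The functors $f_*$ and $f^!$ commute with direct sums of uniformly bounded families that are weakly constructible for one stratification.
- Perverse truncations and perverse subquotients do not enlarge singular support.
- The functor $\boxtimes$ is right t-exact. For affine $f$, the functor $f_*$ is right t-exact and $f_!$ is left t-exact (Artin's theorem).

Since $m$ is affine, the last fact gives
$${}^pD^{\le0}(G)*{}^pD^{\le0}(G)\subset{}^pD^{\le0}(G).\tag{2.1}$$

The functor $k_U*-$ is right adjoint to the inclusion of the left $U$-invariant complexes. The same holds on the right.

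**Lemma 2.1.**

(a) *If $F\in D_{\rm nil}(G)$ and $M\in D(G)$, then $F*M$ and $M*F$ lie in $D_{\rm nil}(G)$.*

(b) *$\mathcal H$ consists of the objects of $D_{\rm nil}(G)$ that are left and right $U$-invariant.*

*Proof* (following [MV]). (a) Exhaust $G$ by compact sets. Let $M_n$ be the restriction of $M$ to the $n$-th set, extended by zero. The map $m$ is proper on the support of $F\boxtimes M_n$, and nilpotence of a covector is invariant under left and right translation. So $F*M_n$ has nilpotent singular support by [KS, 5.4.1, 5.4.4]. This closed condition passes to the homotopy limit $F*M$ [KS, Exercise V.7]. The case of $M*F$ is symmetric.

(b) Conormal vectors to Bruhat cells are nilpotent. Conversely, a nilpotent element of $\mathfrak u^\perp$ lies in $\mathfrak b^\perp$. So the singular support of a $U$-bi-invariant object of $D_{\rm nil}(G)$ is conormal to the Bruhat cells. Now apply [KS, 8.4.1]. ∎

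### 2.2. Integration

Write the Iwasawa decomposition as $G=KS$. Here $S\subset B$ is contractible, and $K$ is compact of real dimension $d$. An orientation of $K$ gives a map $\int:R\Gamma(G,k)[d]\to k$.

Let $p:G\times Y\to Y$ be a projection. Suppose that the cohomology sheaves of a complex $N$ are locally constant on each $gS\times\{y\}$. Then $N$ is pulled back from $K\times Y$ [KS, 2.7.8], so $p_*N$ is a proper direct image. Poincaré–Verdier duality gives
$$\operatorname{Hom}(N,p^*M[d])\xrightarrow{\ \sim\ }\operatorname{Hom}(p_*N,M),\tag{2.2}$$
by applying $p_*$ and composing with $\int$. In the coordinates $(x,xy)$, this applies to $m$ and to any $N$ in the Hecke category $\mathcal H_{G\times G}$ of $G\times G$.

Put $a(g,x)=gxg^{-1}$, and define
$$\mathrm{CH}(M)=a_*(k_G\boxtimes M)[d]\in D_G(G).$$
If $M$ is locally constant along $S$-conjugacy orbits, we may replace $G$ by $K$ in this direct image. This gives the left adjoint of forgetting $K$-equivariance. Restriction from $G$-equivariant to $K$-equivariant complexes is fully faithful [BL, §3.7]. Therefore
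$$\operatorname{Hom}_{D_G(G)}(\mathrm{CH}(M),F)=\operatorname{Hom}_{D(G)}(M,F)\qquad(M\in\mathcal H).\tag{2.3}$$
The counit is the map $\mathrm{CH}(F)\cong F\otimes R\Gamma(G,k)[d]\to F$ given by $\int$. Properness over $K$ also shows that $\mathrm{CH}(\mathcal H)\subset D_{\rm nil}(G)$.

Changes of variables give, for equivariant $F$,
$$\mathrm{CH}(M*M')\cong \mathrm{CH}(M'*M),\qquad \mathrm{CH}(F*M)\cong F*\mathrm{CH}(M).\tag{2.4}$$

### 2.3. Tilting objects

The object $\varepsilon$ is the unit of $\mathcal H$, and $\Delta_w$ is invertible with inverse $\nabla_{w^{-1}}$. When lengths add, $\Delta_x*\Delta_y\cong\Delta_{xy}$ and $\nabla_x*\nabla_y\cong\nabla_{xy}$. For a simple reflection $s$ there is a triangle
$$\Delta_s\to\nabla_s\to\operatorname{Cone}(\varepsilon\to\varepsilon).\tag{2.5}$$

These facts go back to [BY]; see [T, §§2, 4] for this setting over a field. The computations are independent of $k$, as we now recall.

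By §2.2, convolution on $\mathcal H$ is $!$-convolution shifted by $d$. Thus $\varepsilon*-$ is averaging over the contractible universal cover of $B$, which is the identity on $\mathcal H$. Integrating a product of two regular local systems along $B$ gives a regular local system in degree $r$. This yields the product formulas.

After this integration, the stalk of $\Delta_s*\nabla_s$ on $BsB$ is the cohomology of a local system on $\mathbb C^\times$, extended by $!$ at one end and by $*$ at the other. It vanishes. On $B$ one gets $R\Gamma_c(\mathbb C,R)[r+2]=R[r]$. The other order is symmetric. Finally, (2.5) is the open–closed triangle of $\nabla_s$. Its map $\varepsilon\to\varepsilon$ is one minus the monodromy around the divisor $B$.

Let $\mathcal H_\Delta$ be generated under extensions and summands by the $\Delta_w[i]$ with $i\le0$. Let $\mathcal H_\nabla$ be generated in the same way by the $\nabla_w[i]$ with $i\ge0$. Define
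$$\mathcal T=\mathcal H_\Delta\cap\mathcal H_\nabla .$$

Convolving (2.5) with $\nabla_s$ and $\Delta_s$ gives triangles
$$\varepsilon\to\nabla_s*\nabla_s\to\operatorname{Cone}(\nabla_s\to\nabla_s),\qquad
\Delta_s*\Delta_s\to\varepsilon\to\operatorname{Cone}(\Delta_s\to\Delta_s).\tag{2.6}$$
So $\mathcal H_\Delta$ and $\mathcal H_\nabla$ are closed under convolution. They consist of dualizable objects, and duality exchanges them. Hence $\mathcal T$ is a rigid monoidal category.

The fiber $X_s$ of $\nabla_s\to\operatorname{Cone}(\varepsilon\to\varepsilon)\to\varepsilon[1]$ lies in triangles $\varepsilon\to X_s\to\nabla_s$ and $\Delta_s\to X_s\to\varepsilon$. Thus $X_s\in\mathcal T$. Let $\Theta$ be the direct sum of all products $X_{s_1}*\dots*X_{s_n}$ with $0\le n\le\nu$. It generates the same thick subcategory as the $\Delta_w$.

**Proposition 2.2.**

(a) *$\mathcal H^{\le0}$ is generated under extensions and summands by arbitrary direct sums of copies of $\nabla_w[n]$, for $w\in W$ and $n\ge0$. Convolution is right t-exact on $\mathcal H$.*

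(b) *$\mathcal T\subset\mathcal A$, and $\operatorname{Hom}(X,M[i])=\operatorname{Hom}(X,H^iM)$ for $X\in\mathcal T$ and $M\in\mathcal H$.*

(c) *$\Theta$ is a compact projective generator of $\mathcal A$ and an additive generator of $\mathcal T$. The ring $\operatorname{End}\Theta$ is noetherian. An object $M\in\mathcal A$ has finitely generated stalks if and only if $\operatorname{Hom}(\Theta,M)$ is finitely generated over $k$.*

*Proof.* Since $R$ has finite global dimension, $\mathcal H\cap{}^pD^{\le0}$ is generated by sums of copies of the $\Delta_w[\nu+n]$, $n\ge0$. Now $\nabla_w*\Delta_{w_0}\cong\Delta_{ww_0}$, and $\mathcal H_\nabla$ is closed under convolution. This proves (a).

The group $\operatorname{Hom}(\Delta_x,\nabla_y[i])$ is $R$ if $x=y$ and $i=0$, and is zero otherwise. The functor $\operatorname{Hom}(\Delta_x,-)$ commutes with the direct sums in question. Let $X\in\mathcal T$ and $M\in\mathcal A$. Then $\operatorname{Hom}(X,M[i])=0$ for $i>0$, by (a) and $X\in\mathcal H_\Delta$. It also vanishes for $i<0$, since $X\in\mathcal H_\nabla\subset\mathcal H^{\le0}$. This proves the formula in (b).

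If $R\operatorname{Hom}(\Theta,M)=0$, then all $j_w^!M$ vanish and $M=0$. So $\operatorname{Hom}(\Theta,-)$ detects cohomology. By Artin's theorem, $\Delta_w[\nu]$ and $\nabla_w[\nu]$ are perverse. Hence $X[\nu]$ is perverse for $X\in\mathcal T$, and $\operatorname{Hom}(\Theta,X[i])=0$ for $i<0$. Thus $X\in\mathcal A$.

Every object of $\mathcal T$ is now compact projective, so it is a summand of a finite sum of copies of $\Theta$. The ring $\operatorname{End}\Theta$ is finite over $R$, which acts centrally by left monodromy. The last assertion holds because the $R\operatorname{Hom}(\Delta_w,M)$ are the stalks of the $j_w^!M$, up to shift. ∎

So $\mathcal A$ is the category of $k$-linear presheaves on the rigid category $\mathcal T$, and $\otimes$ is Day convolution.

## 3. The functor HC is exact and faithful

For $F\in D_G(G)$ and $M\in D(G)$, the substitution $xz=(xzx^{-1})x$ gives the usual half-braiding
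$$M*F\cong F*M.\tag{3.1}$$
Suppose that $F$ has nilpotent singular support. Then $\mathrm{HC}(F)\cong k_U*F$ lies in $\mathcal H$, by Lemma 2.1. By (2.3), $\mathrm{CH}$ is left adjoint to $\mathrm{HC}$.

**Proposition 3.1.** *On equivariant complexes with nilpotent singular support, $\mathrm{HC}$ is right t-exact and kills no nonzero object.*

*Proof.* We have $\mathrm{HC}(F)*\Delta_{w_0}[\nu]=F*\Delta_{w_0}[\nu]$. So right t-exactness follows from (2.1).

As in [Gi, MV], consider the Springer complex $\Sigma=\mathrm{CH}(k_U)$. Its stalk at a unipotent element $u$ is the cohomology, shifted by $d$, of an $(S^1)^r$-bundle over the Springer fiber $\mathcal B_u$. Since $2\dim\mathcal B_u+r=\dim Z_G(u)$, we get $\Sigma\in{}^pD^{\le0}$.

The stalk of $\Sigma$ at $1$ is $R\Gamma(K,k)[d]$. Integration gives a map $\Sigma\to\delta$ that is surjective on $H^0$ of this stalk. Hence its fiber $\Sigma'$ also lies in ${}^pD^{\le0}$. We do not need this map to split.

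If $\mathrm{HC}(F)=0$, then $F*\Sigma=0$ by (2.4), so $F\cong F*\Sigma'[1]$. By (2.1), $F\in{}^pD^{\le n}$ then implies $F\in{}^pD^{\le n-1}$. Thus $F=0$. ∎

**Proposition 3.2.** *The functor $\mathrm{CH}:\mathcal H\to D_G(G)$ is right t-exact.*

We use three published results.

**(i)** [GP, Theorem 3.2.9] Any $w\in W$ can be carried to an element of minimal length in its conjugacy class by conjugations by simple reflections that never increase length. Any two elements of minimal length in a class are joined by a chain of pairs $y,y'$ of equal length, with $xy=y'x$ and $\ell(xy)=\ell(x)+\ell(y)$ for some $x$.

**(ii)** [GM, Theorem 1.1] Each class contains an element $w$ of minimal length with the following property. Let $J$ be the set of simple reflections occurring in $w$, and let $w_J$ be the longest element of $W_J$. In the positive braid monoid, a power of the lift of $w$ is left divisible by the square of the lift of $w_J$.

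**(iii)** [L1, Proposition 1.2] Let $P=LV$ be a parabolic subgroup with unipotent radical $V$. Let $O$ be a conjugacy class of $L$, and let $g\in G$ have conjugacy class of dimension $b$. Then
$$\dim\{xP:x^{-1}gx\in OV\}\le\dim V-\tfrac12(b-\dim O).$$

*Proof.* By Proposition 2.2(a), it suffices to show that $\mathrm{CH}(\nabla_w)\in{}^pD^{\le0}$. We use induction on $\ell(w)$.

*Step 1: reduction to the elements in (ii).* If $\ell(sws)=\ell(w)$, then either $sws=w$, or a reduced word for $w$ starts or ends with $s$. In both cases $\mathrm{CH}(\nabla_w)\cong\mathrm{CH}(\nabla_{sws})$, by (2.4).

If $y=sws$ has length $\ell(w)-2$, then $\mathrm{CH}(\nabla_w)\cong\mathrm{CH}(\nabla_y*\nabla_s*\nabla_s)$. By (2.6) this is an extension of $\mathrm{CH}(\nabla_y)$, $\mathrm{CH}(\nabla_{ys})$ and $\mathrm{CH}(\nabla_{ys})[1]$. The induction hypothesis applies to these.

For a pair $y,y'$ as in (i), the objects $\nabla_y$ and $\nabla_{y'}$ are conjugate by the invertible object $\nabla_x$. They therefore have isomorphic images under $\mathrm{CH}$. So we may assume that $w$ is as in (ii).

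*Step 2: $J$ contains all simple reflections.* We have $\mathrm{CH}(\nabla_w)=\pi_*\mathcal L[\dim Y_w]$ for a local system $\mathcal L$ on the smooth variety
$$Y_w=\{(g,xU):x^{-1}gx\in BwB\}.$$
Here $\pi(g,xU)=g$ and $\dim Y_w=d+r+\ell(w)$. We show that $Y_w$ is affine, by the argument of Bonnafé and Rouquier for Deligne–Lusztig varieties [BR].

Let $\mathcal O(y_1,\dots,y_n)$ be the variety of sequences of flags in successive relative positions $y_i$. Up to isomorphism, it depends only on the product of the lifts of the $y_i$ in the braid monoid. By (ii), for a suitable number $n$ of copies of $w$,
$$\mathcal O(w,\dots,w)\cong\mathcal O(w_0,\dots).$$
The right side is an iterated affine space bundle over $\mathcal O(w_0)=G/T$, so it is affine.

The map $(g,xB)\mapsto(g,xB,gxB,\dots,g^nxB)$ is a closed embedding of $Y_w/T$ into $G\times\mathcal O(w,\dots,w)$. Thus $Y_w/T$ and $Y_w$ are affine, and Artin's theorem applies.

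*Step 3: general $J$.* Let $P=LV$ be the standard parabolic subgroup of type $J$. By Step 2 for $L$, the complex $M_L=\mathrm{CH}_L(\nabla_w^L)$ lies in ${}^pD^{\le0}(L)$.

Factor $\pi$ as $Y_w\to G\times^PP\to G$. Over the fiber $P$, the first map is the base change of $Y_w^L\to L$. So $\mathrm{CH}(\nabla_w)$ is the parabolic induction of $M_L$: the proper direct image of the complex on $G\times^PP$ associated with $M_L[2\dim V]$. We check that induction is right t-exact (compare [BYD]).

The complex $M_L$ is a finite extension of objects $j_!\mathcal E[n]$. Here $\mathcal E$ is an equivariant local system on an $L$-stable stratum $j:C\hookrightarrow L$, and $n\ge\dim C$. We may assume that all conjugacy classes in $C$ have the same dimension $b_L$. The fibers of $L\to G/\!/G$ are finite unions of classes, so the image of $C$ in $G/\!/G$ has dimension $e=\dim C-b_L$.

Let $f:G\times^PCV\to G$ be the natural map. The points $g$ of its image whose class has dimension $b$ form a set of dimension at most $e+b$. By (iii), the stalk of $f_!\mathcal E[n+2\dim V]$ at such a point lies in degrees at most
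$$2\dim f^{-1}(g)-n-2\dim V\ \le\ -(b-b_L)-\dim C\ =\ -(e+b).$$
This is the required support condition. ∎

The right adjoint of a right t-exact functor is left t-exact. The two propositions therefore give:

**Corollary 3.3.** *$\mathrm{HC}$ is t-exact. The functor $\mathrm{HC}:\mathrm{CS}\to\mathcal A$ is exact and faithful, with left adjoint ${}^pH^0\mathrm{CH}$. By Beck's theorem it is monadic.*

## 4. Proof of Theorem A

### 4.1. Reduction to a map of monads

For $M\in\mathcal H$, the map $\mathrm{HC}(F)\to F$ becomes an isomorphism after convolution with $M$ on either side. So (3.1) gives a half-braiding on $\mathrm{HC}(F)$, and
$$\mathrm{HC}(F)*\mathrm{HC}(F')\cong\mathrm{HC}(F*F').$$
The braiding on $D_G(G)$ is itself given by (3.1). Taking $H^0$ and using Corollary 3.3, we obtain a functor $\mathrm{CS}\to\mathcal Z(\mathcal A)$ compatible with products and braidings. It remains to prove that this functor is an equivalence. The unit of $\mathrm{CS}$ is then the preimage of $\varepsilon$.

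Since $\mathcal A$ is the presheaf category of the rigid category $\mathcal T$, its center is the category of algebras over the monad
$$\mathsf Z(M)=\int^{X,Y\in\mathcal T}\operatorname{Hom}(X\otimes Y,\varepsilon)\otimes_k(X\otimes M\otimes Y)
=\int^{X\in\mathcal T}X\otimes M\otimes X^\vee .$$
This is due to Day and Street [DS]. On a central object $Z$, a morphism $e:X\otimes Y\to\varepsilon$ acts by $X\otimes Z\otimes Y\cong Z\otimes X\otimes Y\to Z$.

Both categories are thus monadic over $\mathcal A$, and it suffices to show that the induced map of monads is invertible. We describe it explicitly. Fix $M\in\mathcal A$, put $F=\mathrm{CH}(M)$, and let $\eta:M\to F$ be the unit of (2.3). For $e:X*Y\to\varepsilon$, let $\theta_e$ be the composite
$$X*M*Y\xrightarrow{\ \eta\ }X*F*Y\cong F*X*Y\xrightarrow{\ e\ }F*\varepsilon\cong\mathrm{HC}(F).$$
The maps $H^0(\theta_e)$ assemble to the map of monads
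$$\theta:\mathsf Z(M)\to H^0\mathrm{HC}(F)=\mathrm{HC}({}^pH^0\mathrm{CH}(M)).$$

### 4.2. The map $\theta$ is an isomorphism

Let $\mu(x,z,y)=xzy$. For $M'\in D(G)$ and $N\in D(G\times G)$, define
$$\Phi(M',N)=\mu_*\big(N_{x,y}\boxtimes M'_z\big),$$
where the subscripts indicate the variables. In particular $\Phi(M',X\boxtimes Y)=X*M'*Y$.

The substitution $z'=xzx^{-1}$ and the equivariance of $F$ give an isomorphism
$$\Phi(F,N)\cong F*m_*N,\tag{4.1}$$
natural in $N$. For $N=X\boxtimes Y$ it is the half-braiding.

Put $N_1=m^*\varepsilon[d]$. The substitution $v=xy$ gives an isomorphism
$$\Phi(M',N_1)\cong\mathrm{CH}(M')*\varepsilon,\tag{4.2}$$
natural in $M'$. Consider the composite
$$\Phi(M,N_1)\xrightarrow{\ \eta\ }\Phi(F,N_1)\cong F*m_*N_1\xrightarrow{\ \int\ }F*\varepsilon.\tag{4.3}$$

In the coordinates $(x,z',v)$, both (4.1) and (4.2) identify $\Phi(F,N_1)$ with $(F*\varepsilon)\otimes R\Gamma(G,k)[d]$. The last factor comes from the variable $x$. Thus (4.3) is the convolution with $\varepsilon$ of
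$$\mathrm{CH}(M)\xrightarrow{\mathrm{CH}(\eta)}\mathrm{CH}(F)\xrightarrow{\ \int\ }F.$$
This is the identity, by the triangle identity for (2.3). **So (4.3) is an isomorphism.**

We now replace $N_1$ by an object of the Hecke category. Using convolution on $G\times G$, set
$$N_0=(\delta\boxtimes k_U)*N_1*(k_U\boxtimes\delta)\longrightarrow N_1 .$$
The complex $N_1$ has nilpotent singular support. It is left $U$-invariant in $x$ and right $U$-invariant in $y$. So $N_0\in\mathcal H_{G\times G}$ by Lemma 2.1. Since $k_U*M*k_U=M$, the map
$$\Phi(M,N_0)\to\Phi(M,N_1)\tag{4.4}$$
is an isomorphism.

By adjunction and (2.2), for $X,Y\in\mathcal T$ we have
$$\operatorname{Hom}(X\boxtimes Y,N_0[i])=\operatorname{Hom}(X\boxtimes Y,N_1[i])=\operatorname{Hom}(X*Y,\varepsilon[i]).\tag{4.5}$$
This vanishes for $i\neq0$.

Apply Proposition 2.2 to $G\times G$. The object $\Theta\boxtimes\Theta$ is tilting and generates all standard objects, so it is a projective generator of $\mathcal A_{G\times G}$. Morphisms between external products of tilting objects satisfy the Künneth formula: the derived formula holds for standard objects mapping to costandard objects, and hence on their thick closures. So (4.5) shows that $N_0\in\mathcal A_{G\times G}$ and that
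$$N_0=\int^{X,Y\in\mathcal T}\operatorname{Hom}(X*Y,\varepsilon)\otimes_k(X\boxtimes Y).$$

By Proposition 2.2(a), the functor $\Phi(M,-):\mathcal H_{G\times G}\to\mathcal H$ is right t-exact. It also commutes with direct sums. Hence $H^0\Phi(M,-)$ preserves colimits on the heart, and
$$H^0\Phi(M,N_0)=\mathsf Z(M).$$

Let $X\boxtimes Y\to N_0$ correspond to $e$ under (4.5). By naturality of (4.1), composing $\Phi(M,X\boxtimes Y)\to\Phi(M,N_0)$ with (4.4) and (4.3) gives $\theta_e$. Thus $\theta$ is $H^0$ of the composite of the isomorphisms (4.4) and (4.3). This proves the equivalence.

Finally, $\mathrm{HC}$ and $\mathrm{CH}$ preserve finite generation of stalks. Since $\mathrm{HC}$ is faithful, every $F\in\mathrm{CS}$ is a quotient of ${}^pH^0\mathrm{CH}(\mathrm{HC}(F))$. This proves the last assertion of Theorem A. ∎

The last paragraph also compares our definition with Lusztig's. Over a field, the simple objects of $\mathrm{CS}$ of finite rank are exactly the perverse constituents of the complexes $\mathrm{CH}(M)$, for constructible $M\in\mathcal H$.

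## 5. Proof of Theorem B

Let $k$ be algebraically closed. We write $\otimes$ as juxtaposition. By Theorem A, it suffices to study $\mathcal Z(\mathcal A)$.

The argument uses only that $\mathcal T$ is rigid and has an additive generator with noetherian endomorphism ring. In particular it applies equally to Soergel bimodules of any finite Coxeter group.

### 5.1. Reduction to one cell

The category $\mathcal A_c$ consists of the subquotients of finite sums of copies of $\Theta L\Theta$, for $L\in c$. So it is a finite abelian category. It is stable under tensoring with finitely generated objects of $\mathcal A$.

For finitely generated $M$, let $\pi(M)$ be its largest quotient in $\mathcal A_c$. The functor $\pi$ is left adjoint to the inclusion. By rigidity it commutes with both actions of $\mathcal T$. Right exactness then gives
$$\pi(M)=M\otimes\pi(\varepsilon)=\pi(\varepsilon)\otimes M.$$
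So $\mathcal A_c$ is monoidal, with unit $\pi(\varepsilon)$.

Let $q:\mathcal A_c\to\mathcal Q$ be the quotient by the objects with no composition factor in $c$. These objects are stable under both actions of $\mathcal T$, by the definition of a cell. Using presentations by objects of $\mathcal T$, we see that $\otimes$ descends to a right exact product on $\mathcal Q$. We write $\mathbf 1$ for its unit.

**Lemma 5.1.** *We have $\mathrm{CS}_c\simeq\mathcal Z(\mathcal Q)$. Each simple character sheaf of finite rank defines a nonzero object of $\mathrm{CS}_c$ for exactly one $c$.*

*Proof.* In each of $\mathcal A$, $\mathcal A_c$ and $\mathcal Q$, a half-braiding is the same as a multiplicative family of isomorphisms $XZ\cong ZX$, natural in $X\in\mathcal T$. Indeed, such a family extends uniquely along presentations, and descends along the localizations $\pi$ and $q$. In particular, $\mathcal Z(\mathcal A_c)$ is the full subcategory of $\mathcal Z(\mathcal A)$ lying over $\mathcal A_c$.

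The fully faithful left adjoint of $q$ commutes with both actions of $\mathcal T$, again by rigidity. So the exact functor $\mathcal Z(\mathcal A_c)\to\mathcal Z(\mathcal Q)$ has a fully faithful left adjoint. It is therefore the Serre quotient by its kernel. This proves the first assertion.

Let $Z$ be a simple central object of finite rank. Choose a simple subobject $L\subset Z$ in $\mathcal A$, and let $c$ be its cell. The map of central objects $\mathsf Z(L)\to Z$ is nonzero, hence surjective. Thus $Z\in\mathcal A_c$, and $Z$ has a composition factor in $c$. If the same holds for $c'$, then $\mathcal A_c$ and $\mathcal A_{c'}$ contain each other, so $c=c'$. ∎

It remains to construct a finite tensor category $\mathcal C$ with $\mathcal Z(\mathcal Q)\simeq\mathcal Z(\mathcal C)$. From now on, the letter $P$, with or without decorations, denotes a projective object of $\mathcal Q$. We need three properties.

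**(Q1)** *Projective objects have left and right duals. Their duals and products are projective.*

Indeed, $P$ is a summand of the image of an object of $\mathcal T$, so it has all iterated duals. Tensoring with such an object has an exact right adjoint, and so preserves projectives. Each dual $P^\vee$ is a summand of $P^\vee PP^\vee$, hence is projective.

**(Q2)** *For any simple $L\in\mathcal Q$, every object is a subquotient of some $PLP'$.*

This follows from the definition of $\mathcal A_c$, since every object of $\mathcal Q$ is a quotient of a projective.

**(Q3)** *If $P_0\ne0$, then every projective is a summand of some $PP_0P'$.*

Indeed, by (Q1), (Q2) and adjunction, each simple $L$ satisfies $\operatorname{Hom}(PP_0P',L)\ne0$ for suitable $P,P'$.

### 5.2. A projectivity lemma

The next lemma replaces the decomposition theorem. Its Perron–Frobenius argument is adapted from Kildetoft, Mackaay, Mazorchuk and Zimmermann [KMMZ].

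**Lemma 5.2.** *Let $F_1,\dots,F_n$ be nonzero linear endofunctors of a nonzero finite abelian category, and put $F=\bigoplus F_i$. Assume the following.*

- *Each $F_i$ has both adjoints. These adjoints and all composites $F_iF_j$ are finite direct sums of functors $F_l$.*
- *For each simple $L$, every object is a subquotient of a finite sum of copies of $FL$.*

*Then some $F_i$ sends every object to a projective object.*

*Proof.* The $F_i$ are exact and preserve projectives. Let $F^R$ be the right adjoint of $F$. Each $F_i$ is the right adjoint of its left adjoint, so it is a summand of a multiple of $F^R$. Thus the second hypothesis also holds for $F^R$.

It follows that $\operatorname{Hom}(FQ,L)=\operatorname{Hom}(Q,F^RL)\neq0$ for all nonzero projective $Q$ and simple $L$. So $F$ acts on the indecomposable projectives by a strictly positive matrix. By the Perron–Frobenius theorem there are $\lambda>0$ and an additive function $\phi$ on projectives, positive on nonzero objects, with $\phi(FQ)=\lambda\phi(Q)$.

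Let $g(M)$ be the value of $\phi$ on the projective cover of $M$. Then $g(FM)\le\lambda g(M)$. Equality holds exactly when $F$ carries the projective cover of $M$ to that of $FM$.

Write $F^m\cong\bigoplus_jF_j^{\oplus a_{jm}}$. For a nonzero projective $Q$ we have $\sum_ja_{jm}\lambda^{-m}\phi(F_jQ)=\phi(Q)$. So for some $i$, the sequence $a_{im}\lambda^{-m}$ does not tend to zero.

For any $M$, the nonnegative sequence $\lambda^{-m}g(F^mM)$ is nonincreasing. Its successive differences
$$\sum_ja_{jm}\lambda^{-m}\big(g(F_jM)-\lambda^{-1}g(FF_jM)\big)$$
therefore tend to zero. All terms are nonnegative, so $g(FF_iM)=\lambda g(F_iM)$.

Let $Q\to F_iM$ be a projective cover, with kernel $N$. Then $FQ\to FF_iM$ is also a projective cover. By adjunction, every map $Q\to F^RL$ with $L$ simple kills $N$.

Consider the objects $Y$ such that every map $Q\to Y$ kills $N$. They are closed under finite sums and subobjects. They are closed under quotients because $Q$ is projective. Hence they include $Q$, and $N=0$. ∎

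### 5.3. The finite tensor category

Choose a simple quotient $\mathbf 1\to I$ in $\mathcal Q$, with kernel $J$. Define the full subcategories
$$\mathcal M=\{M\in\mathcal Q:M\xrightarrow{\sim}MI\},\qquad
\mathcal C=\mathcal C_c=\{M\in\mathcal M:M\xrightarrow{\sim}IM\}.$$

The defining conditions say that $MJ\to M$, respectively $JM\to M$, is zero. So both categories are closed under subquotients and finite sums, and are finite abelian. Both contain $I$, because $J\to IJ$ and $J\to JI$ are surjective and $J\to I$ is zero.

Thus $\mathcal C$ is monoidal with simple unit $I$, and $\mathcal M$ is a $(\mathcal Q,\mathcal C)$-bimodule category. The functor $-\otimes I$ is left adjoint to the inclusion $\mathcal M\subset\mathcal Q$. So the projective objects of $\mathcal M$ are the summands of the objects $PI$.

**Lemma 5.3.**

(a) *For $M\in\mathcal Q$, the object $PMP'$ is projective in $\mathcal Q$.*

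(b) *For $M\in\mathcal M$, the object $PM$ is projective in $\mathcal M$.*

(c) *Every object of $\mathcal Q$ embeds in a projective. In $\mathcal M$, projectives and injectives coincide.*

(d) *For $N$ projective in $\mathcal M$, the functor $-\otimes N:\mathcal Q\to\mathcal M$ is exact.*

*Proof.* Let $P_i$ be the indecomposable projectives of $\mathcal Q$.

(a) By (Q1) and (Q2), Lemma 5.2 applies to the nonzero functors among the $P_i\otimes-\otimes P_j$. One of them takes only projective values. By (Q3) and (Q1), so do all the functors $P\otimes-\otimes P'$.

(b) Let $L\in\mathcal M$ be simple. A surjection $PI\to L$ gives a nonzero map $I\to P^\vee L$, which is injective because $I$ is simple. So every object of $\mathcal M$ is a subquotient of some $P'P^\vee L$. Apply Lemma 5.2 to the nonzero functors $P_i\otimes-$ on $\mathcal M$, and then use (Q3).

(c) Choose a surjection $P\to\mathbf 1$. The map $PMP\to M$ is adjoint to a map $M\to P'MP''$, where $P'$ and $P''$ are duals of $P$. If $M'$ is its kernel, then $PM'P\to M$ is zero and has image $M'$. So $M'=0$, and the target is projective by (a).

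Next, embed $I$ in an injective object $E$ of $\mathcal M$. The object $PE$ is injective, since $P\otimes-$ has an exact left adjoint. The inclusion $PI\subset PE$ splits by (b). So projectives are injective. The converse follows by counting indecomposables.

(d) We may assume $N=PI$. Choose a surjection $P'\to\mathbf 1$. By (a), the functor $P'\otimes-\otimes P$ carries short exact sequences to split ones. These remain exact after tensoring with $I$. Since $P'\otimes-$ is exact and faithful, $-\otimes PI$ is exact. ∎

**Proposition 5.4.** *Right multiplication identifies $\mathcal C$ with the category of $\mathcal Q$-module endofunctors of $\mathcal M$. The category $\mathcal C$ is a finite tensor category.*

*Proof.* A module endofunctor $\Psi$ satisfies $\Psi(M)=\Psi(MI)=M\Psi(I)$. Taking $M=I$ shows that $\Psi(I)\in\mathcal C$. This proves the first assertion.

Any additive endofunctor of $\mathcal M$ that commutes with the functors $P\otimes-$ is exact. Indeed, if $P$ surjects onto $\mathbf 1$, then $P\otimes-$ reflects exactness, and it splits all short exact sequences by Lemma 5.3(b).

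In particular, for $Y\in\mathcal C$ the functor $-\otimes Y$ is exact, and so has both adjoints. By (Q1), these adjoints commute with the functors $P\otimes-$. They are therefore exact too. Projective presentations now show that their canonical lax or oplax $\mathcal Q$-module structures are invertible. So they are given by objects of $\mathcal C$, which are the two duals of $Y$. ∎

### 5.4. The double centralizer property

Let $\mathcal E$ be the category of right exact $\mathcal C$-module endofunctors of $\mathcal M$. By Lemma 5.3(b), the projectives of $\mathcal M$ are stable under $\mathcal C$. So $\mathcal E$ is abelian, with kernels and cokernels computed on projectives.

The following statement is analogous to the double centralizer theorem used in [MMMTZ].

**Proposition 5.5.** *The functor $\rho:\mathcal Q\to\mathcal E$, $M\mapsto M\otimes-$, is an equivalence.*

*Proof.* It is exact by Lemma 5.3(d).

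Given $P$, let $P^\vee$ be the dual for which $P\otimes-$ is left adjoint to $P^\vee\otimes-$. The $\mathcal C$-module functor
$$\alpha:\mathcal M\to\mathcal C,\quad N\mapsto IPN,$$
is left adjoint to the $\mathcal C$-module functor
$$\beta:\mathcal C\to\mathcal M,\quad Y\mapsto P^\vee Y .$$

For $N'\in\mathcal M$ we have $\rho(N'P)=(N'\otimes-)\circ\alpha$. A module functor out of $\mathcal C$ is determined by its value on $I$. So for $\Psi\in\mathcal E$,
$$\operatorname{Hom}_{\mathcal E}(\Psi,\rho(N'P))=\operatorname{Hom}(\Psi\beta,\,N'\otimes-)=\operatorname{Hom}(\Psi(P^\vee I),N').$$
For $\Psi=\rho(M)$, the last group is
$$\operatorname{Hom}(MP^\vee I,N')=\operatorname{Hom}(MP^\vee,N')=\operatorname{Hom}(M,N'P).$$
The resulting bijection is inverse to the map induced by $\rho$.

Some $P'IP$ is a nonzero projective of $\mathcal Q$, by Lemma 5.3(a). By (Q3), every projective is therefore a summand of an object $N'P$. So $\rho$ is bijective on morphisms into projectives. Every object of $\mathcal Q$ is the kernel of a map between projectives, by Lemma 5.3(c). Since $\rho$ is exact, it is fully faithful.

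Now take $P$ to be a projective generator. Then $\beta(I)=P^\vee I$ is an injective cogenerator of $\mathcal M$, by Lemma 5.3(c). Each $N\in\mathcal M$ thus embeds in some $\beta(I^{\oplus m})$. This embedding factors through the unit $N\to\beta\alpha N$, so the unit is injective. It splits when $N$ is projective.

Hence each $\Psi\in\mathcal E$ embeds in
$$\Psi\beta\alpha=\rho\big(\Psi(P^\vee I)\,P\big).$$
Applying this also to the cokernel, we write $\Psi$ as the kernel of a map between objects in the image of $\rho$. Since $\rho$ is exact and full, $\Psi$ lies in its essential image. ∎

We finish with the standard argument for Morita invariance of the center, as in [BFO, §3.4]. By Propositions 5.4 and 5.5, each of $\mathcal Q$ and $\mathcal C$ is the centralizer of the other on $\mathcal M$. So both $\mathcal Z(\mathcal Q)$ and $\mathcal Z(\mathcal C)$ are the category of right exact bimodule endofunctors of $\mathcal M$.

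The resulting equivalence $\mathcal Z(\mathcal Q)\to\mathcal Z(\mathcal C)$ sends $Z$ to $ZI\cong IZ$, with the restricted half-braiding. It is monoidal because $ZIZ'I\cong ZZ'I$. It is braided by naturality of half-braidings. Together with Lemma 5.1, this proves Theorem B. ∎

## 6. The cell categories need not be semisimple

Let $G=SL_2$, and let $k$ be algebraically closed of characteristic $2$.

The category $\mathcal A$ has two simple objects with trivial monodromy. One is $k_G[3]$. It forms a cell by itself, because its convolutions with tilting objects are sums of copies of it. The other then also forms a cell by itself, because convolution preserves unipotence of monodromy.

So each of the two categories $\mathcal C_c$ has a single simple object. If both were semisimple, Theorem B would give exactly two simple character sheaves with unipotent monodromy.

Now consider the Grothendieck–Springer sheaf ${}^pH^0\mathrm{CH}(k_B[1])$, which has unipotent monodromy. On the regular semisimple locus it is the shifted local system $k[W]$. This has two trivial composition factors, so $k_G[3]$ occurs twice. Every other factor is supported on $\mathcal U$ or on $-\mathcal U$, where $\mathcal U$ is the unipotent variety.

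At a regular element of either set the stalk has dimension one, not two. Comparing Euler characteristics, we find a factor supported on each set. There are thus at least three simple character sheaves with unipotent monodromy, and one of the two categories $\mathcal C_c$ is not semisimple.
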